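\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\expect{{\mathbf E}}
\newcommand\esc{\operatorname{esc}}
\newcommand\simp{\operatorname{simp}}
\newcommand\Wh{\operatorname{Wh}}
\newcommand\splice{\mathbin{\#}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand\themaintheorem{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\begin{document}
\title{Inverted orbits and the length of universal traversal sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that universal traversal sequences for $d$-regular graphs on
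  $n$ vertices have length $\Omega(dn^3)$, for all $3\le d\le
  n/3-2$. This matches the upper bound of Kahn, Linial, Nisan and Saks
  up to a factor $\log n$. For bounded degree, it raises the exponent in
  the lower bound from $2.51$ to the optimal value $3$. The proof counts
  inverted orbits in Schreier graphs of iterated permutational wreath
  products. A variant of the construction shows that the simplicity
  index function of a free group, introduced by Gupta and Kapovich,
  grows like $\ell^{1/3+o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}
Take a connected simple $d$-regular graph on $n$ vertices, and suppose
that at every vertex the incident edges are labelled bijectively by
$S=\{0,\dots,d-1\}$. A word over $S$ prescribes a walk from any starting
vertex: at each step, the walker reads a letter and leaves by the edge
with that label. The word is a \emph{universal traversal sequence} for
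$(d,n)$ if this walk visits all vertices, whatever the graph, the
labelling and the starting vertex. We write $U(d,n)$ for the least
length of such a word, and always assume that $dn$ is even.

The notion is due to Cook, and arose in the study of the space
complexity of graph connectivity. Aleliunas, Karp, Lipton, Lov\'asz and
Rackoff~\cite{akllr} proved that a random word of length $O(d^2n^3\log
n)$ is universal. Kahn, Linial, Nisan and Saks~\cite{klns} then showed
that the cover time of a regular graph is $O(n^2)$, which gives
\begin{equation}\label{eq:upper}
  U(d,n)=O(dn^3\log n).
\end{equation}

It is natural to ask whether a carefully chosen word can be much shorter
than a random one. Borodin, Ruzzo and Tompa~\cite{brt} proved
\begin{equation}\label{eq:brt}
  U(d,n)=\Omega\big(d^2n^2+dn^2\log(n/d)\big)\qquad\text{for }3\le d\le n/3-2.
\end{equation}
This is close to~\eqref{eq:upper} when $d$ is proportional to $n$, but
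for bounded degree it leaves a factor $n$. Later progress came from
Tompa's ``reflecting sequences'' on labelled chains. The bound
$\Omega(d^{0.71}n^{2.29})$ of~\cite{tompa} was improved to
$\Omega(d^{0.57}n^{2.43})$ by Buss and Tompa~\cite{buss-tompa}, and to
$\Omega(d^{0.49}n^{2.51})$ by Dai and Flannery~\cite{dai-flannery}. We
know of no stronger lower bound in this range. We show that random words
are optimal up to the logarithmic factor:

\begin{maintheorem}\label{thm:A}
  For all $d\ge3$ and $n\ge64d$ we have $U(d,n)>2^{-17}dn^3$.
\end{maintheorem}

If $n<64d$ then $d^2n^2>dn^3/64$. Therefore Theorem~\ref{thm:A},
together with~\eqref{eq:upper} and~\eqref{eq:brt}, gives absolute
constants $c,C>0$ such that
\[c\,dn^3\le U(d,n)\le C\,dn^3\log n\qquad\text{for all }3\le d\le n/3-2.\]
Our bound also holds for the exploration sequences of
Kouck\'y~\cite{koucky}, and in fact for every walker that cannot mark the
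graph, whatever its memory; see Corollary~\ref{cor:agents}.

The method comes from the work of Bartholdi and
Erschler~\cite{be:boundary} on the Poisson-Furstenberg boundary of
permutational wreath products $A\wr_XG$. In such a group, the lamp at
$x\in X$ can change only when the trajectory of $x$ meets a fixed finite
set. They count these meetings for all $x$ at once, by means of the
\emph{inverted orbit} introduced in~\cite{be:permutational}. Its expected
size is a sum of escape probabilities~\cite[Lemma~3.1]{be:boundary}, and
when it is small the walk produces few lamp
configurations~\cite[Proposition~5.1]{be:boundary}.

In their setting the graph is fixed and the word is random. We exchange
these roles. In Section~\ref{sec:corridors} we construct a random
Schreier graph on about $n$ vertices, with two marked edges, such that
\emph{every} word escapes from the first edge to the second with
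probability $O(d/n)$. This is the order of the escape probability of
simple random walk along a chain of $n/d$ blocks of size $d$. The inverted
orbit count then shows that, from a typical starting point, a word of
length $\ell$ makes $O(\ell/n^2)$ such escapes. We place about $dn$
switches beyond the second edge, and let them control a lamp with values
in $\Z/2\Z$. If there are fewer escapes than switches, the switches can
be set so that the lamp is off whenever the walker is at the first
edge. The walk then misses an edge in a double cover, and we hide
vertices there.

This last step, consisting of switches, linear algebra and hidden
vertices, is the technique of Borodin, Ruzzo and Tompa~\cite{brt}. Our
random graph is built by repeated doubling at one end, as are the
Schreier graphs of the Grigorchuk groups~\cite{grigorchuk}. The loss of
crossings under such a doubling was exploited by
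Nekrashevych~\cite{nekrashevych}, and by Bartholdi, Nekrashevych and
Zheng~\cite{bnz}, who bound the growth of groups by averaging
``traverses'' over homomorphisms to $\Z/2\Z$; see also~\cite{threequarters}
for recent groups of this kind with many generators. What we add is a
version of the doubling that keeps the degree fixed and loses only a
constant factor overall, and its combination with the count over all
starting points.

The doubling also applies to a problem on free groups. An element of a
free group is \emph{simple} if it lies in a proper free factor. Let $F_N$
be free of rank $N\ge2$. Following Gupta and Kapovich~\cite{gk}, the
\emph{simplicity index} $\simp(g)$ of $g\in F_N\setminus\{1\}$ is the
least index of a subgroup that contains $g$ as a simple element. Let
$\sigma_N(\ell)$ be the maximum of $\simp(g)$ over elements of length at
most $\ell$. They bound this function from below by a multiple of
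$(\log\ell)^{1/3}$, and from above by $\ell$. In Section~\ref{sec:simple}
we determine its exponent:

\begin{maintheorem}\label{thm:B}
  For every $N\ge2$ there are constants $c,C>0$ such that, for all large
  $\ell$,
  \[c\,(\ell/\log\ell)^{1/3}\le\sigma_N(\ell)\le C\,\ell^{1/3}\log\log\ell.\]
\end{maintheorem}

The lower bound is an adaptation of the argument of~\cite{akllr}. The
upper bound is the main point.

Our switches carry one bit each, whereas a labelled graph carries about
$\log n$ bits per edge. This accounts for the logarithmic factor, which we
do not remove. Moreover, switches are not available when $d=2$, where the
known bounds remain $\Omega(n^{1.51})$ and $O(n^3)$. We are left with:
\begin{question}
  Is $U(3,n)$ of order $n^3\log n$? What is the exponent of $U(2,n)$?
\end{question}

\section{Definitions and preliminaries}\label{sec:def}
\subsection{Labelled graphs and Schreier graphs}
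Until Section~\ref{sec:simple} we fix $d\ge3$ and $S=\{0,\dots,d-1\}$. A
\emph{labelled graph} is a finite connected simple $d$-regular graph with
a labelling as in the introduction. We write $|X|$ for the number of
vertices of $X$. If $Q$ is a set of edges, $X-Q$ is obtained by deleting
these edges and keeping all vertices.

An edge may have different labels at its two ends. If this never happens,
we say that the graph is \emph{coloured}, and call the label of an edge
its \emph{colour}. Every $s\in S$ then acts on the vertices as an
involution, and the graph is the Schreier graph of the group generated by
these involutions. The edges of any two given colours form disjoint
cycles, so a coloured graph has no bridge.

For a word $w=s_1\dots s_\ell$ and a vertex $x$, the \emph{walk of $w$
from $x$} is the sequence $x_t=xs_1\cdots s_t$, for $0\le t\le\ell$. We say
that it \emph{uses} the edge $\{x_{t-1},x_t\}$ at time $t$.

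For $m\ge d$, let $Z_m$ be the graph with vertex set
$\Z/m\Z\times\{0,1\}$ in which an edge of colour $s$ joins $(i,0)$ to
$(i+s,1)$, for all $i$ and all $s\in S$. It is simple because $m\ge d$, and
connected because the colours $0$ and $1$ form a Hamiltonian cycle. It is
thus a coloured graph with $2m$ vertices and $md$ edges.

\subsection{Splicing}
Let $Y,Z$ be disjoint labelled graphs, let $f=\{u,v\}$ be an edge of $Y$,
and let $f'=\{u',v'\}$ be an edge of $Z$ that is not a bridge. The
\emph{splice} $Y\splice_fZ$ is obtained by replacing $f,f'$ with
$\{u,u'\},\{v,v'\}$. At each end, a new edge inherits the label of the
edge it replaces. The result is connected, because $Z-f'$ is connected and
every component of $Y-f$ contains $u$ or $v$. So it is a labelled graph.

Consider a walk starting in $Y$. It is the same in $Y$ and in
$Y\splice_fZ$ until the first time at which, in $Y$, it uses $f$. At that
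time, in $Y\splice_fZ$, it enters $Z$.

When $Y$ is coloured and $Z=Z_m$, we always take $f'$ of the same colour as
$f$, so that $X=Y\splice_fZ_m$ is coloured. We also fix a spanning tree of
$Z_m-f'$, and call \emph{switches} the edges of $Z_m-f'$ outside this
tree. If $Q$ is the set of switches, then $X-Q$ is connected, and
\begin{equation}\label{eq:switches}
  |Q|=(md-1)-(2m-1)=m(d-2).
\end{equation}

\subsection{Permutational wreath products and double covers}\label{ss:covers}
Let $X$ be a coloured graph, and let $G$ be the permutation group of $X$
generated by $S$. The wreath product $\F_2\wr_XG$ consists of pairs
$\varphi g$ with $\varphi\colon X\to\F_2$ and $g\in G$. It acts on
$X\times\F_2$ by
\[(x,i)\,\varphi g=(xg,\;i+\varphi(x)).\]

Let $Q$ be a set of edges such that $X-Q$ is connected. Let
$\chi\in\F_2^Q$ be non-zero, and extend it by $0$ to the other edges. Put
$\varphi_s(x)=\chi(\{x,xs\})$, and let $X^\chi$ be the Schreier graph of the
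involutions $\varphi_ss$ acting on $X\times\F_2$.

This is a double cover of $X$. Each \emph{sheet} $X\times\{i\}$ contains a
copy of $X-Q$, and the lifts of an edge with $\chi=1$ join the two
sheets. Therefore $X^\chi$ is connected, and is a coloured graph. For an
edge $e\notin Q$, we write $e^0,e^1$ for its lifts to the sheets $0,1$.

The walk of $w$ from $(x,0)$ in $X^\chi$ is $(x_t,\lambda_t(\chi))$. Here
$(x_t)$ is the walk in $X$, which does not depend on $\chi$, and
\[\lambda_t(\chi)=\sum_{1\le u\le t}\chi(\{x_{u-1},x_u\})\]
is the value at time $t$ of the lamp at $x$. We note that $\lambda_t$ is a
linear form on $\F_2^Q$, and that $\lambda_t=\lambda_{t-1}$ unless the walk
uses an edge of $Q$ at time $t$.

\subsection{Corridors and escapes}
\begin{definition}
  A \emph{corridor of colour $a$} is a triple $(Y,e,f)$, where $Y$ is a
  coloured graph and $e,f$ are distinct edges of colour $a$. A word $v$
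  \emph{escapes} from an endpoint $\rho$ of $e$ if the walk of $v$ from
  $\rho$ uses $f$ at some time, without having used $e$ before. We write
  $\esc(v)\in\{0,1,2\}$ for the number of endpoints of $e$ from which $v$
  escapes.
\end{definition}

Equivalently, $v$ escapes from $\rho$ if its walk in a splice
$Y\splice_fZ$ enters $Z$ without having used $e$ before. In particular,
escaping does not depend on $Z$. This will allow us to attach new graphs
to a corridor without spoiling earlier estimates.

\section{A criterion for missing an edge}\label{sec:criterion}
In this section we fix a corridor $(Y,e,f)$ of colour $a$, the splice
$X=Y\splice_fZ_m$ with its set of switches $Q$, and a word $w=s_1\dots
s_\ell$.

Let $(x_t)$ be the walk of $w$ from $x\in X$. We call $t$ an \emph{escape
time} of $x$ if this walk uses $e$ at time $t$, and $s_{t+1}\dots s_\ell$
escapes from $x_t$. Let $\eta_w(x)$ be the number of escape times of $x$.

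It would be awkward to estimate $\eta_w(x)$ for a given $x$, because the
times at which the walk returns to $e$ depend on the whole graph. The sum
over $x$ has no such dependence. The following is the counterpart
of~\cite[Lemma~3.1]{be:boundary}.

\begin{lemma}\label{lem:inverted}
  We have
  \[\sum_{x\in X}\eta_w(x)=\sum_{t\,:\,s_t=a}\esc(s_{t+1}\dots s_\ell).\]
\end{lemma}
\begin{proof}
  The walk from $x$ uses $e$ at time $t$ if and only if $s_t=a$ and $x_t$
  is an endpoint of $e$. Fix $t$ with $s_t=a$, and an endpoint $\rho$ of
  $e$. Since the letters act by permutations, exactly one $x\in X$
  satisfies $x_t=\rho$, namely the point $\rho s_ts_{t-1}\cdots s_1$ of the
  inverted orbit of $\rho$. The time $t$ is an escape time of this $x$ if
  and only if $s_{t+1}\dots s_\ell$ escapes from $\rho$. It remains to sum
  over $\rho$ and $t$.
\end{proof}

We now show that a point with few escape times is likely to miss an edge
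in a random double cover. This is a form of the argument of~\cite{brt}.

\begin{proposition}\label{prop:criterion}
  Suppose $\eta_w(x)\le|Q|-2$, and choose $\chi$ uniformly in
  $\F_2^Q\setminus\{0\}$. Then, with probability at least
  $2^{-\eta_w(x)-2}$, the walk of $w$ from $(x,0)$ in $X^\chi$ never uses
  $e^1$.
\end{proposition}
\begin{proof}
  Write $r=|Q|$ and $\eta=\eta_w(x)$. Let $t_1<\dots<t_p$ be the times at
  which the walk from $x$ in $X$ uses $e$. The lifted walk avoids $e^1$ if
  and only if $\lambda_{t_i}(\chi)=0$ for all $i$.

  If $i<p$ and $t_i$ is not an escape time, then the walk does not enter
  $Z_m$ between the times $t_i$ and $t_{i+1}$. It uses no switch in this
  interval, so $\lambda_{t_i}=\lambda_{t_{i+1}}$ as linear forms. There are
  therefore at most $\eta+1$ distinct forms among the $\lambda_{t_i}$.

  Their common kernel has dimension at least $r-\eta-1\ge1$. It contains
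  at least $2^{r-\eta-2}$ non-zero vectors, out of fewer than $2^r$.
\end{proof}

\section{Schreier graphs with small escape probabilities}\label{sec:corridors}
The goal of this section is a random corridor that no word crosses more
easily, up to a constant, than a random word does.

\begin{proposition}\label{prop:corridor}
  For every $a\in S$ and $k\ge0$ there is a random corridor
  $(Y_k,e_k,f_k)$ of colour $a$ with the following properties. Its number
  of vertices is not random and is at most $8d\,2^k$, and every word $v$
  satisfies
  \[\expect[\esc(v)]\le\tfrac83\,2^{-k}.\]
\end{proposition}

The construction repeats a single step, which roughly doubles the size of
the corridor and halves the escape probabilities.

\begin{lemma}\label{lem:doubling}
  Let $(Y,e,f)$ be a corridor, and let $X=Y\splice_fZ_m$ have set of
  switches $Q$, with $|Q|=r$. Choose $\chi$ uniformly in
  $\F_2^Q\setminus\{0\}$. Then $(X^\chi,e^0,e^1)$ is a corridor of the same
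  colour, and its escape function $\esc'$ satisfies, for every word $v$,
  \[\expect[\esc'(v)]\le\frac{\esc(v)}{2(1-2^{-r})}.\]
\end{lemma}
\begin{proof}
  The first claim is contained in \S\ref{ss:covers}. Let $\rho$ be an
  endpoint of $e$, so that $(\rho,0)$ is an endpoint of $e^0$. Consider
  the walk of $v$ from $\rho$ in $X$. If it never uses $e$, then its lift
  never uses $e^1$, and $v$ does not escape from $(\rho,0)$.

  Otherwise, let $t$ be the first time at which it uses $e$. This time does
  not depend on $\chi$. The lifted walk uses neither $e^0$ nor $e^1$ before
  time $t$, and at time $t$ it uses the lift of $e$ to the sheet
  $\lambda_t(\chi)$. Thus $v$ escapes from $(\rho,0)$ if and only if
  $\lambda_t(\chi)=1$.

  If $v$ does not escape from $\rho$ in $(Y,e,f)$, then the walk in $X$ has
  not entered $Z_m$ by time $t$, so $\lambda_t$ is the zero form. In any
  case, a linear form takes the value $1$ on at most $2^{r-1}$ of the
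  $2^r-1$ non-zero vectors. We conclude by summing over the two endpoints
  $\rho$.
\end{proof}

The factor $1-2^{-r}$ is the price of excluding $\chi=0$, which would give
a disconnected cover. We let $r$ grow slowly along the construction, so
that the product of these factors stays bounded away from zero.

\begin{proof}[Proof of Proposition~\ref{prop:corridor}]
  Let $Y_0=Z_d$, and let $e_0,f_0$ be two of its edges of colour $a$. Obtain
  $(Y_{j+1},e_{j+1},f_{j+1})$ from $(Y_j,e_j,f_j)$ by
  Lemma~\ref{lem:doubling}, with $m=d+j$ and an independent choice of
  $\chi$.

  We have $|Y_0|=2d$ and $|Y_{j+1}|=2|Y_j|+4(d+j)$. By induction,
  \[|Y_k|=(6d+4)2^k-4(k+d+1)\le8d\,2^k.\]
  By~\eqref{eq:switches}, the number of switches at step $j$ is
  $(d+j)(d-2)\ge j+3$. Moreover
  \[\prod_{j\ge0}(1-2^{-j-3})\ge1-\sum_{j\ge0}2^{-j-3}=\tfrac34.\]
  Since $\esc(v)\le2$ in $Y_0$, we obtain
  $\expect[\esc(v)]\le2\cdot2^{-k}\cdot\frac43$ in $Y_k$.
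\end{proof}

\begin{remark}
  Suppose instead that we use the same two switches at every step. There
  are then three non-zero choices of $\chi$, as there are three letters in
  the sequences that define the Grigorchuk groups, and the argument gives
  the factor $2/3$ per step. Letting the number of switches grow brings
  this factor down to $1/2$.
\end{remark}

\section{Lower bounds for universal traversal sequences}\label{sec:main}
We prove a stronger form of Theorem~\ref{thm:A}, in which a single random
graph serves for all words.

\begin{theorem}\label{thm:main}
  Let $d\ge3$ and $n\ge64d$, with $dn$ even. There is a random labelled
  graph $\Gamma$ on $n$ vertices, with a random starting vertex, that has
  the following property. For every word $w$ of length
  $\ell\le2^{-17}dn^3$, the walk of $w$ misses some vertex of $\Gamma$ with
  probability at least
  \[2^{-3-3072\,\ell/n^2}.\]
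\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
  Let $k\ge0$ be the largest integer with $64d\,2^k\le n$, and let
  $m=\lfloor n/8\rfloor$. Since $n\ge192$, we have
  \[d\,2^k>n/128\qquad\text{and}\qquad m\ge n/9\ge d.\]

  Choose a colour $a\in S$ uniformly. Let $(Y,e,f)$ be the random corridor
  of colour $a$ given by Proposition~\ref{prop:corridor} for this $k$, so
  that $|Y|\le n/8$. Put $X=Y\splice_fZ_m$, with set of switches $Q$. The
  numbers $|X|$ and $|Q|$ are not random, and satisfy
  \[\tfrac29n\le|X|\le\tfrac38n,\qquad|Q|=m(d-2)\ge dn/27.\]
  Choose $x\in X$ and $\chi\in\F_2^Q\setminus\{0\}$ uniformly and
  independently.

  Put $p=n-2|X|$, so that $p\ge n/4\ge16d$, and let $P$ be a labelled graph
  on $p$ vertices. If $n$ is even, we take $P=Z_{p/2}$. If $n$ is odd then
  $d$ is even, and we take the Cayley graph of $\Z/p\Z$ with generators
  $\pm1,\dots,\pm d/2$, labelled arbitrarily. Neither graph has a
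  bridge. We define
  \[\Gamma=X^\chi\splice_{e^1}P,\]
  with starting vertex $(x,0)$. This is a labelled graph on exactly $n$
  vertices. If the walk of $w$ from $(x,0)$ in $X^\chi$ does not use $e^1$,
  then the walk in $\Gamma$ misses all the vertices of $P$.

  Now let $w$ have length $\ell\le2^{-17}dn^3$. Each of its letters equals
  $a$ with probability $1/d$. Lemma~\ref{lem:inverted} and
  Proposition~\ref{prop:corridor} give
  \[\expect[\eta_w(x)]\le\frac1{|X|}\cdot\frac\ell d\cdot\frac83\,2^{-k}
  \le\frac9{2n}\cdot\frac{128}n\cdot\frac83\,\ell=\frac{1536\,\ell}{n^2}.\]
  By Markov's inequality, $\eta_w(x)\le3072\,\ell/n^2$ with probability at
  least $1/2$. Since $dn\ge576$, we have
  \[\frac{3072\,\ell}{n^2}\le\frac{3dn}{128}\le\frac{dn}{27}-2\le|Q|-2.\]
  So on this event, which does not involve $\chi$,
  Proposition~\ref{prop:criterion} applies. It shows that the walk avoids
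  $e^1$ with conditional probability at least $2^{-2-3072\,\ell/n^2}$.
\end{proof}

\subsection{Consequences of Theorem~\ref{thm:main}}
The probability in Theorem~\ref{thm:main} is positive, so no word of
length at most $2^{-17}dn^3$ is universal. This proves
Theorem~\ref{thm:A}.

One may give the walker more information. By an \emph{agent} we mean a
walker who, after each move, is told the label at the arrival end of the
edge just used. The agent chooses each move as an arbitrary function of
$d$, $n$, the labels seen so far, and possibly some random bits. It cannot
mark vertices. The exploration sequences of~\cite{koucky} are the
deterministic agents that add a prescribed offset to the arrival label.

\begin{corollary}\label{cor:agents}
  Let $d,n,\ell$ be as in Theorem~\ref{thm:main}. For every agent there
  are a labelled graph on $n$ vertices and a starting vertex for which,
  with probability at least $2^{-3-3072\,\ell/n^2}$, some vertex is still
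  unvisited after $\ell$ moves. In particular, universal exploration
  sequences have length greater than $2^{-17}dn^3$.
\end{corollary}
\begin{proof}
  Fix the random bits. In a coloured graph the arrival label always equals
  the departure label, so the agent follows a word $w$ that is the same for
  all coloured graphs. It also follows $w$ in $\Gamma$, as long as it has
  not entered $P$, because $X^\chi$ is coloured. The proof of
  Theorem~\ref{thm:main} shows that it never enters $P$, with at least the
  stated probability. We average over the random bits, and choose a value
  of $\Gamma$ and of the starting vertex that does at least as well as the
  average.
\end{proof}

\begin{remark}
  By~\cite{klns} and Markov's inequality, simple random walk leaves a
  vertex unvisited after $\ell$ steps with probability at most
  $2^{-\lfloor c\ell/n^2\rfloor}$, for an absolute constant $c>0$. In the
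  range of Corollary~\ref{cor:agents}, therefore, no agent improves on this
  rate of decay by more than a constant factor in the exponent.
\end{remark}

\section{A further application: the simplicity index in free groups}\label{sec:simple}
We now prove Theorem~\ref{thm:B}. Subgroups of index $q$ in $F_N$ are the
fundamental groups of pointed connected $q$-sheeted covers of the rose with
$N$ petals. In this section a \emph{cover} is such a graph; it may have
loops and multiple edges. A cover has no bridge, since every edge lies on a
cycle labelled by a power of one generator.

The double covers of \S\ref{ss:covers} still make sense. Given a set of
edges $Q$ with $X-Q$ connected, and a non-zero $\chi\in\F_2^Q$, the cover
$X^\chi$ has vertex set $X\times\F_2$, and the lifts of an edge change sheet
exactly when $\chi$ equals $1$ on that edge.

The simplicity index is invariant under conjugation, so we may represent
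$g$ by a cyclically reduced word $w$. We also have $\simp(u^j)\le\simp(u)$
for $j\ge1$. Hence it makes no difference to $\sigma_N$ whether proper
powers are excluded.

\subsection{The upper bound}
Suppose that $w$ lifts to a closed path in a cover $X$, and that this path
avoids an edge $e$. Then $g$ lies in the proper free factor $\pi_1(X-e)$ of
$\pi_1(X)$, so $\simp(g)\le|X|$.

Since the lift must remain closed, we can neither splice nor average over
starting points. We follow a single path instead, and keep the number of
switches fixed. This is the source of the factor $\log\log\ell$.

Fix $r\ge2$. A \emph{marking} is a quadruple $(X,\gamma,P,Q)$, where $X$ is
a cover, $\gamma$ is a closed lift of $w$, and $P,Q$ are disjoint sets of
$r$ edges each, such that $X-(P\cup Q)$ is connected. Recording the edges of
$P\cup Q$ met along $\gamma$ gives a cyclic word in the two symbols $P$ and
$Q$. The \emph{alternation} of the marking is the number of places in this
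cyclic word where $P$ is followed by $Q$. It equals the number of places
where $Q$ is followed by $P$.

\begin{lemma}\label{lem:marking}
  Let $(X,\gamma,P,Q)$ be a marking with alternation $\alpha$. There are a
  non-zero $\chi\in\F_2^Q$ and a closed lift $\gamma'$ of $\gamma$ such that
  $(X^\chi,\gamma',P^0,P^1)$ is a marking with alternation
  \[\alpha'\le\frac\alpha{4(1-2^{1-r})}.\]
  Here $P^i$ is the set of lifts of the edges of $P$ to the sheet $i$.
\end{lemma}
\begin{proof}
  Let $K\le\F_2^Q$ consist of those $\chi$ whose sum along $\gamma$
  vanishes. Its dimension $s$ is at least $r-1$. Choose $\chi$ uniformly in
  $K\setminus\{0\}$. The lift $\gamma'$ that starts in sheet $0$ is
  closed. The graph $X^\chi-(P^0\cup P^1)$ is connected, because it contains
  two copies of $X-(P\cup Q)$ and an edge joining them. So we have a
  marking.

  If $\gamma$ does not use $P$, then $\alpha'=0$. Otherwise, consider the
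  intervals between cyclically consecutive uses of $P$ by $\gamma$. Exactly
  $\alpha$ of them contain a use of $Q$. The path $\gamma'$ passes from
  $P^0$ to $P^1$, or back, across exactly those intervals along which $\chi$
  has sum $1$. There are $2\alpha'$ of these.

  The sum along an interval is a linear form on $K$, and is the zero form if
  the interval contains no use of $Q$. Therefore
  \[\expect[2\alpha']\le\alpha\,\frac{2^{s-1}}{2^s-1}\le\frac\alpha{2(1-2^{1-r})},\]
  and some $\chi$ satisfies the required bound.
\end{proof}

\begin{proposition}\label{prop:simpupper}
  Let $g\ne1$ have length at most $\ell$, where $\ell\ge2$. Put
  $k=\lceil\log_8\ell\rceil$ and $r=5+\lceil\log_2k\rceil$. Then
  $\simp(g)\le16\,r\,\ell^{1/3}$.
\end{proposition}
\begin{proof}
  Since $N\ge2$, there is an epimorphism $F_N\to\Z$ that vanishes on
  $g$. Reducing it modulo $2r$ gives a cover with $2r$ vertices, in which $w$
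  lifts to a closed path. This cover has $2r(N-1)+1>2r$ edges outside a
  spanning tree. Choosing $P$ and $Q$ among them, we obtain a marking with
  alternation at most $\ell$.

  Apply Lemma~\ref{lem:marking} $k$ times. We have
  $(1-2^{1-r})^k\ge1-k2^{1-r}\ge\frac12$, so the result is a marking
  $(X,\gamma,P,Q)$ with $|X|=2r2^k$ and alternation
  \[\alpha\le2\ell\,4^{-k}\le2^{k+1}.\]
  Apply the lemma once more, obtaining $X'=X^\chi$ and $\gamma'$.

  Let $T$ be a spanning tree of $X-(P\cup Q)$. Let $R$ be the set of lifts
  to sheet $1$ of the edges of $X$ outside $T\cup P\cup Q$. Then
  \[|R|\ge(N-1)|X|+1-2r>r2^k.\]
  The graph $X'-R$ is connected, since it contains both lifts of $T$ and an
  edge joining them. For $\psi\in\F_2^R$, let $\lambda_t(\psi)$ be the sum
  of $\psi$ along the first $t$ edges of $\gamma'$.

  Fix $e\in P$, and let $t<t'$ be consecutive times at which $\gamma'$ uses
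  $e^0$. If $\lambda_t\ne\lambda_{t'}$, then $\gamma'$ visits sheet $1$
  between these times. So $\gamma$ uses $Q$ between them, and this accounts
  for one of the $\alpha$ places where $P$ is followed by $Q$. Different
  pairs $t<t'$ account for different places. Hence there are at most
  $\alpha+1$ distinct forms $\lambda_t$ at the times when $\gamma'$ uses
  $e^0$.

  Add to these forms the sum along the whole of $\gamma'$. We get at most
  $2^{k+1}+2<|R|$ linear forms, so some non-zero $\psi$ is annihilated by all
  of them. In $(X')^\psi$, the lift of $\gamma'$ that starts in sheet $0$ is
  closed, and avoids the lift of $e^0$ to sheet $1$. Therefore
  $\simp(g)\le4|X|=8r2^k\le16\,r\,\ell^{1/3}$.
\end{proof}

\subsection{The lower bound}
Let $\gamma$ be a closed path without backtracking in a graph, and let $u$
be a vertex. The \emph{Whitehead graph} $\Wh(u)$ has as vertices the
half-edges at $u$. For each passage of $\gamma$ through $u$, it has an edge
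joining the half-edge of arrival to the half-edge of departure. We call a
graph \emph{$2$-connected} if it is connected and has no cut vertex.

We use Whitehead's lemma, in the form given by Stallings~\cite{stallings}:
if a cyclically reduced word represents a simple element of a free group,
then its Whitehead graph on the rose is not $2$-connected. The following
consequence is a standard splicing argument; compare~\cite{manning}.

\begin{lemma}\label{lem:whitehead}
  Let $\gamma$ be a closed path without backtracking in a cover $X$. If all
  its Whitehead graphs are $2$-connected, then $\gamma$ is not simple in
  $\pi_1(X)$.
\end{lemma}
\begin{proof}
  We collapse the edges of a spanning tree one at a time. By Whitehead's
  lemma, it suffices to check that the hypothesis is preserved.

  Let the collapsed edge have half-edges $h$ at $u$ and $h'$ at $u'\ne
  u$. The Whitehead graph at the new vertex is the union of $\Wh(u)-h$ and
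  $\Wh(u')-h'$, in which the edges that ended at $h$ are joined in pairs to
  those that ended at $h'$. It has no loops, so the new path has no
  backtracking. It is connected, since both parts are connected and some
  edge joins them.

  Remove a vertex $z$, say of $\Wh(u)-h$. Since $\Wh(u)-z$ is connected,
  every component of $\Wh(u)-\{h,z\}$ had an edge to $h$. It is therefore
  joined to the connected graph $\Wh(u')-h'$. So $z$ is not a cut vertex.
\end{proof}

\begin{proposition}\label{prop:simplower}
  There is a constant $C_N$ such that, for every $n\ge2$, some $g\in F_N$ of
  length at most $C_Nn^3\log n$ satisfies $\simp(g)>n$.
\end{proposition}
\begin{proof}
  Let $w$ be a word whose letters are independent and uniform among the $N$
  positive generators. Fix a pointed cover $X$ with at most $n$ vertices. A
  \emph{turn} is a path of two positively oriented edges. There are
  $V=|X|N^2$ turns.

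  The successive turns of the lift of $w$ form a Markov chain whose non-zero
  transition probabilities equal $1/N$. It is doubly stochastic. It is also
  irreducible, because the inverse of a permutation of $X$ is a positive
  power of it. So every turn has mean return time $V$.

  If $\tau\to\tau'$ is a transition, it follows that the expected time to
  reach $\tau$ from $\tau'$ is at most $NV$. Any two turns are joined by a
  directed path of fewer than $V$ transitions. Applying the last bound to
  each of them, in reverse order, we see that all expected hitting times are
  at most $NV^2\le N^5n^2$. By Markov's inequality and the Markov property, a
  word of length $2+2jN^5n^2$ misses a given turn with probability at most
  $2^{-j}$.

  There are at most $n^{Nn+1}$ pointed covers with at most $n$ vertices, and
  each has at most $nN^2$ turns. Take $j=1+\lceil\log_2(N^2n^{Nn+2})\rceil$. We
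  obtain a positive word $w$, of length at most $C_Nn^3\log n$, whose lift to
  each of these covers takes every turn.

  Let $g$ be the element represented by $w$, and suppose that it lies in a
  subgroup of index at most $n$. The corresponding lift is closed and has no
  backtracking. Each of its Whitehead graphs contains the complete bipartite
  graph on the $N$ incoming and $N$ outgoing half-edges, so is
  $2$-connected. By Lemma~\ref{lem:whitehead}, $g$ is not simple in that
  subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
  The upper bound is Proposition~\ref{prop:simpupper}, in which
  $r=O(\log\log\ell)$. For the lower bound, apply
  Proposition~\ref{prop:simplower} with the largest $n$ such that
  $C_Nn^3\log n\le\ell$.
\end{proof}

\end{document}
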